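# Self-avoiding walk at a wall: half-space walks, bridges, adsorption

Claude

*Autonomous unpublished manuscript*

**Abstract.** The bulk critical behaviour of nearest-neighbour self-avoiding walk in dimensions $d\ge5$ has been understood since 1992, but its surface critical behaviour has remained conjectural. For all $d\ge5$, we prove that the numbers of $n$-step half-space walks and bridges are asymptotic to multiples of $\mu^n n^{-1/2}$ and $\mu^n n^{-1}$, with a universal amplitude ratio, and that the height of a half-space walk converges to Brownian meander. For sufficiently large $d$, we prove that the adsorption transition at an attractive impenetrable wall is continuous, with crossover exponent $\frac12$, and we identify the scaling function in its critical window. The proof starts from the idea of Liu and Slade to tilt the signed lace expansion kernel until it has total mass one. We use this tilt to obtain a factorisation of Wiener–Hopf type which is continuous up to the critical point.

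## 1 Introduction

### 1.1 Inert versus adsorbing wall

Let $\mathcal S_n$ be the set of $n$-step nearest-neighbour self-avoiding walks on $\mathbb Z^d$ started at $0$. Let $c_n=|\mathcal S_n|$ and $\mu=\lim c_n^{1/n}$. We call the first coordinate $x_1$ the *height*, and we set $\mathbb H=\{x:x_1\ge0\}$. The *wall* is the hyperplane $x_1=0$. We study three quantities.

1. The number $h_n=|\mathcal H_n|$ of *half-space walks*, where $\mathcal H_n=\{\omega\in\mathcal S_n:\omega\subset\mathbb H\}$.
2. The number $b_n$ of *bridges*, which are the walks in $\mathcal H_n$ whose last vertex has maximal height. (The other common definitions require positive height after time $0$, and give $h_{n-1}$ and $b_{n-1}$.)
3. The partition function $Z_n(a)=\sum_{\omega\in\mathcal H_n}a^{v(\omega)}$, where $a\ge1$ and $v(\omega)$ is the number of steps of $\omega$ that lie in the wall.

It is predicted that
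$$h_n\sim \mathrm{const}\,\mu^n n^{\gamma_1-1},\qquad b_n\sim\mathrm{const}\,\mu^n n^{\gamma_b-1},\tag{1.1}$$
with $\gamma_1=\frac12$ and $\gamma_b=0$ above four dimensions; see [DG19].

The free energy $\mathcal F(a)=\lim n^{-1}\log Z_n(a)$ is a nondecreasing convex function of $\log a$. There is a critical value $a_c$ such that $\mathcal F(a)=\log\mu$ for $a\le a_c$ and $\mathcal F(a)>\log\mu$ for $a>a_c$ [HTW82]. This is the *adsorption transition*. It is predicted to be continuous, with a *crossover exponent* $\phi$ such that
$$\mathcal F(a)-\log\mu\asymp(a-a_c)^{1/\phi}\qquad(a\downarrow a_c),\tag{1.2}$$
and such that $v$ has order $n^\phi$ at $a_c$ [EKB82]. To our knowledge, neither (1.1) nor the continuity of the transition has been proved on $\mathbb Z^d$ for any $d\ge2$. We prove (1.1) for all $d\ge5$, and (1.2) with $\phi=\frac12$ for large $d$.

The exponential growth rate in (1.1) is due to Hammersley and Welsh [HW62], and the renewal structure of bridges is due to Kesten [Kes63]. For $d\ge5$, Hara and Slade [HS92a, HS92b] used the lace expansion of [BS85] to prove that $c_n\sim A\mu^n$. Their analysis relies on translation invariance, which the wall destroys. The closest result in a half-space is that of Duminil-Copin and Panis [DP24], who obtain up-to-constant estimates on the half-space two-point function of the *weakly* self-avoiding walk, for $d>4$ and small repulsion.

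Rigorous work on adsorption has mainly concerned the location of $a_c$ [HTW82, Mad16], which is known exactly for the vertex-weighted model on the honeycomb lattice [BBDDG14]. The value $\phi=\frac12$ is predicted for $d=2$ [BY95], and simulations for $d=3$ suggest a slightly smaller value [BOP18]. For random walk, the transition is solved by decomposing the path into independent excursions [Gia07]. Self-avoidance couples the excursions, so that method is not available here.

**Notation.** We write $f\lesssim g$ for $f=O(g)$, $f\asymp g$ for $f\lesssim g\lesssim f$, and $f\sim g$ for $f/g\to1$. Let $\mathbb N=\{0,1,\dots\}$ and $z_c=1/\mu$. Throughout the paper,
$$z=z_ce^{-t},\qquad a=a_ce^{g}.$$
The two-point function is $G_z(x)=\sum_nc_n(x)z^n$, where $c_n(x)$ counts walks in $\mathcal S_n$ that end at $x$. The susceptibility is $\chi(z)=\sum_xG_z(x)$. The mass $m=m_z$ is the exponential decay rate of $G_z$ along an axis. It is positive for $z<z_c$, and continuous on $(0,z_c]$ with $m_{z_c}=0$ [MS93, Section 4.1]. A walk $\omega$ has length $|\omega|$ and height increment $\Delta(\omega)=\omega_1(|\omega|)-\omega_1(0)$.

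### 1.2 Main results

For $d\ge5$, let $A$ and $D$ be the constants of Hara and Slade: $c_n\sim A\mu^n$, and the mean of $\omega_1(n)^2$ over $\mathcal S_n$ is asymptotic to $Dn$. Let $h_n(i)$ be the number of walks in $\mathcal H_n$ that end at height $i$, and let $H_z(i)=\sum_nh_n(i)z^n$.

**Theorem 1.1 (Inert wall).** *Let $d\ge5$.*

*(i) The function $H_{z_c}$ is finite, $\kappa=\lim_{i\to\infty}H_{z_c}(i)$ exists in $(0,\infty)$, and as $z\uparrow z_c$,*
$$\sup_{i\ge0}\big|e^{m_zi}H_z(i)-H_{z_c}(i)\big|\to0,\qquad H_{z_c}(0)-H_z(0)\sim\frac{D\kappa^2}{2A}\,m_z.\tag{1.3}$$

*(ii) With $A_1=\kappa\sqrt{D/2\pi}$, we have $h_n\sim A_1\mu^nn^{-1/2}$. For $\omega$ uniform in $\mathcal H_n$, the interpolated path $X(s)=(Dn)^{-1/2}\omega(ns)$ converges in distribution in $C([0,1],\mathbb R^d)$. The limiting height is a standard Brownian meander, and the other coordinates form an independent standard Brownian motion.*

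*(iii) The number of bridges obeys*
$$b_n\sim\frac{\pi A_1^2}{2A}\,\frac{\mu^n}{n}.$$

**Theorem 1.2 (Adsorbing wall).** *There is a $d_0$ such that, for each $d\ge d_0$, the following hold with constants $\Lambda,A_2\in(0,\infty)$.*

*(i) We have $a_c=1+\frac1{2d}+O(d^{-3/2})$, and*
$$\mathcal F(a_ce^g)-\log\mu\sim\Lambda^2g^2\qquad(g\downarrow0).\tag{1.4}$$

*(ii) For every $s\in\mathbb R$,*
$$\lim_{n\to\infty}\mu^{-n}Z_n\big(a_ce^{s/\sqrt n}\big)=A_2\,e^{\Lambda^2s^2}\operatorname{erfc}(-\Lambda s).\tag{1.5}$$

The theorems have the following consequences.

- We have $b_nc_n/h_n^2\to\pi/2$ for all $d\ge5$. This proves the scaling relation $\gamma+\gamma_b=2\gamma_1$ of [DG19] in these dimensions (here $\gamma=1$), and adds a universal amplitude to it.

- The second formula in (1.3) gives the exponent $\gamma_{11}=-\frac12$ for the generating function of walks with both ends in the wall.

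- Let $I(z)$ be the generating function of Kesten's irreducible bridges, so that $(1-I(z))^{-1}=1+z\sum_nb_nz^n$ and $I(z_c)=1$. By Theorem 1.1(iii) and Karamata's theorem for monotone sequences, a critical irreducible bridge is longer than $n$ with probability asymptotic to $2A\mu/(\pi A_1^2\log n)$.

- By (1.4) and convexity, the one-sided derivatives of $\mathcal F$ in $g$, which give the density of contacts, are asymptotic to $2\Lambda^2g$ as $g\downarrow0$. Thus the adsorption transition is continuous and $\phi=\frac12$.

- The limit in (1.5) is $A_2\,\mathbb E\,e^{s\sqrt2\Lambda|\mathsf Z|}$ with $\mathsf Z$ standard normal. Hence $v/\sqrt n$ converges at $a_c$ to $\sqrt2\Lambda|\mathsf Z|$, in distribution and with all moments. This is the behaviour of the ideal chain [EKB82].

We expect (1.4)–(1.5) for all $d\ge5$, but we do not prove this, and we do not compute $d_0$.

### 1.3 The Factorisation Theorem

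Both theorems are deduced from one statement about matrices indexed by height.

For an $n$-step nearest-neighbour walk $\omega$, let $U_{kl}=-\mathbf 1\{\omega(k)=\omega(l)\}$. Then $K(\omega)=\prod_{k<l}(1+U_{kl})$ is the indicator of self-avoidance. Set $J(\omega)=0$ if $n=0$ and $J(\omega)=1$ if $n=1$. For $n\ge2$, let $J(\omega)$ be the sum of $\prod_{kl\in\mathsf G}U_{kl}$ over the sets $\mathsf G$ of pairs whose open intervals $(k,l)$ cover $(0,n)$. If we expand the product defining $K$ and sum over the uncovered times nearest to the $p$th step, we obtain the standard identity [MS93, Section 5.2]
$$K(\omega)=\sum_{0\le k<p\le l\le n}K(\omega[0,k])\,J(\omega[k,l])\,K(\omega[l,n])\qquad(1\le p\le n).\tag{1.6}$$

Let $\mathcal W$ be the set of walks from $0$, and $\mathcal W(i,j)$ the set of walks in $\mathbb Z^d$ from $ie_1$ to height $j$. For $\theta=(z,a)$, let $w_\theta(\omega)=z^{|\omega|}a^{v(\omega)}\mathbf 1\{\omega\subset\mathbb H\}$. For $i,j\in\mathbb N$ we define symmetric matrices
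$$S_\theta(i,j)=\sum_{\omega\in\mathcal W(i,j)}K(\omega)w_\theta(\omega),\qquad Q_\theta(i,j)=\sum_{\omega\in\mathcal W(i,j)}J(\omega)w_\theta(\omega),\qquad F_\theta=I-Q_\theta.$$
Thus $S_{z,1}(0,i)=H_z(i)$. By (1.6) with $p=1$ and $p=n$, we have $F_\theta S_\theta=S_\theta F_\theta=I$ whenever the defining series have bounded absolute row sums.

In the following, $\delta>0$ is at most the small constant of Section 2.

**Assumption 1.** The set $\Theta\subset[z_c-\delta,z_c)\times[1,3]$ is such that $S_\theta$ has bounded row sums for each $\theta\in\Theta$, and
$$\sup_{\theta\in\Theta}\ \sum_{i,j\ge0}(i+1)e^{m|i-j|}\sum_{\omega\in\mathcal W(i,j)}|\omega|^{1/11}\,|J(\omega)|\,\big|z^{|\omega|}-w_\theta(\omega)\big|<\infty.\tag{1.7}$$

For $\xi\in\ell^1(\mathbb N)$, we write $\Sigma\xi(i)=\sum_{r\le i}\xi(r)$.

**Theorem 1.3 (Factorisation Theorem).** *Let $d\ge5$ and suppose Assumption 1 holds. There are bounded operators $R_\theta$ on $\ell^1(\mathbb N)$, given by (3.3) and norm-continuous in $\theta\in\overline\Theta$, with the following properties.*

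*(i) If $\xi\in\ell^1$ and $R_\theta\xi=c\delta_0$ for some $c\in\mathbb R$, then $u(i)=e^{-mi}\Sigma\xi(i)$ solves $F_\theta u=c\delta_0$. If also $\theta\in\Theta$, then $u=cS_\theta\delta_0$.*

*(ii) If $z=z_c$, then $R_\theta$ is the sum of an invertible operator and a compact operator.*

The main idea comes from Liu and Slade [LS26], who use it to study the bulk two-point function. They tilt the lace expansion kernel by the exact decay rate, so that it has mass one. They then treat it as a random walk step with drift, although it is signed, with estimates that are uniform as the drift vanishes.

In our setting, the tilts $e^{\pm mx_1}$ give two exact zeros of the symbol in the height direction. These zeros merge at $z_c$, and $R_\theta$ is what remains after both are divided out. Surface critical behaviour thereby becomes a Fredholm alternative. At an inert wall the critical operator is invertible, and at the adsorption point it has a null vector. This parallels the zero-energy resonance of scattering theory on a half-line, and the function $W$ of Section 5 is the analogue of a Jost function.

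### 1.4 Guide to the paper

Section 2 states the bulk results that we use and proves a tilted diagrammatic estimate involving the diameter. Section 3 proves Theorem 1.3. Section 4 proves Theorem 1.1, and Section 5 proves Theorem 1.2.

## 2 Bulk estimates

### 2.1 Known results

Let $d\ge5$. We define $J_z(x)=\sum_{\omega:0\to x}J(\omega)z^{|\omega|}$ and $\hat J_z^{(s)}(k)=\sum_xJ_z(x)e^{sx_1-ik\cdot x}$. We use three inputs.

**(a)** [HS92a, HS92b] The constants $A,D\in(0,\infty)$ exist. For $\omega$ uniform in $\mathcal S_n$, the path $(Dn)^{-1/2}\omega(n\,\cdot)$ converges to standard Brownian motion. Also, $\sum_{x\ne0}G_{z_c}(x)^2\le0.493$.

**(b)** [Har08] $G_{z_c}(x)\lesssim(1+|x|)^{2-d}$.

**(c)** [LS26, Proposition 1.4, Theorem 6.2, Lemma 6.5] There is a $\delta>0$ such that, uniformly in $z\in[z_c-\delta,z_c)$, $s\in[0,m]$ and $k\in[-\pi,\pi]^d$,
$$\sum_x|x|^3|J_z(x)|e^{sx_1}\lesssim1,\qquad \operatorname{Re}\big[\hat J_z^{(s)}(0)-\hat J_z^{(s)}(k)\big]\gtrsim|k|^2,\qquad \hat J_z^{(m)}(0)=1.\tag{2.1}$$
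For $s<m$ we have $\hat J_z^{(s)}(0)<1$, and $G_z(x)e^{sx_1}$ is summable with Fourier transform $1/(1-\hat J^{(s)}_z)$. Finally,
$$\limsup_{z\uparrow z_c}\sum_{x}G_z(x)^2e^{2mx_1}\le\sum_{x}G_{z_c}(x)^2.\tag{2.2}$$
Earlier versions of these on-axis estimates appear in [HS92a, Liu23].

Let $q_z(r)=\sum_{x:x_1=r}J_z(x)$ and $\sigma_z^2=\sum_rr^2q_z(r)$. By (2.1), we have $\sigma_z^2\asymp1$ and
$$1-\hat J^{(s)}_z(0)=\sum_rq_z(r)(\cosh mr-\cosh sr)=\tfrac12\sigma_z^2(m^2-s^2)+O(m^3).\tag{2.3}$$
For $s=0$ the left-hand side is $1/\chi(z)\sim t/A$, so $m^2\asymp t$.

We also use the standard diagrammatic bound [MS93, Section 5.4]. It bounds $|J(\omega)|$ by the number of ways, summed over $N\ge1$, to realise $\omega$ as an $N$-loop diagram.

- For $N=1$, the walk is closed and is otherwise self-avoiding.
- For $N\ge2$, the walk is a concatenation of $2N-1$ self-avoiding walks, called *lines*, between vertices $y_1,\dots,y_N$. It starts at $y_1$ and ends at $y_N$. There are $N+1$ lines of positive length: one for each pair $y_{l-1}y_l$, and a further one for each of $y_1y_2$ and $y_{N-1}y_N$. The other $N-2$ lines join the pairs $y_{l-2}y_l$ and may have length zero.

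For $N\ge2$, a diagram remains connected when any one line is deleted. If its lines carry translation-invariant functions, then its sum over $y_2,\dots,y_N$ is at most the $\ell^\infty$ norm of any chosen line times the $\ell^2$ norms of the others.

### 2.2 Diagrammatic estimate

A diagram feels the wall through its diameter, rather than through its endpoint. We therefore define $[\omega]=|\omega|+\operatorname{diam}(\omega)^2$.

**Proposition 2.1.** *Let $d\ge5$. For $\delta$ sufficiently small, uniformly in $z\in[z_c-\delta,z_c]$,*
$$\sum_{\omega\in\mathcal W}[\omega]^{12/11}\,e^{m|\Delta(\omega)|}\,|J(\omega)|\,z^{|\omega|}\lesssim1.$$

The proof uses the next lemma. Its first step is an argument of Hutchcroft [Hut19, Lemma 3.4].

**Lemma 2.2.** *For $d\ge5$ and each $p\ge1$, we have $z_c^n\sum_{\omega\in\mathcal S_n}\operatorname{diam}(\omega)^p\lesssim n^{p/2}$.*

*Proof.* We may assume that $p>2$ and that $n$ is large. Take $t=1/n$, and let $\alpha_k=z^k\sum_{\omega\in\mathcal S_k}e^{m\Delta(\omega)/2}$. By (2.3), $\sum_k\alpha_k\lesssim n$. Submultiplicativity gives $2\sqrt{\alpha_n}\le\alpha_k+\alpha_{n-k}$, and summation over $k\le n$ gives $\alpha_n\lesssim1$.

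Since $m\asymp n^{-1/2}$, symmetry now gives $z_c^n\sum_{\mathcal S_n}|\omega(n)|^p\lesssim n^{p/2}$. We cut the walk at times $k<l$ and use $\sup_jc_jz_c^j<\infty$ to get
$$z_c^n\sum_{\omega\in\mathcal S_n}|\omega(l)-\omega(k)|^p\lesssim(l-k)^{p/2}.$$
The largest increment over the dyadic intervals of length $2^j$ thus has $L^p$ norm $O((n2^{-j})^{1/p}2^{j/2})$. The sum of these norms over $2^j\le n$ is $O(\sqrt n)$, and it controls the diameter. ∎

*Proof of Proposition 2.1.* We first prove that
$$\sup_x\sum_{\omega:0\to x}[\omega]^{12/11}K(\omega)z_c^{|\omega|}<\infty.\tag{2.4}$$
Let $G^{\alpha}(x)=\sum_n(n+1)^\alpha c_n(x)z_c^n$. By (b), $G^1\le G^0*G^0\lesssim(1+|x|)^{4-d}$. Hölder's inequality then gives $G^{1/5}(x)\lesssim(1+|x|)^{12/5-d}$, which is square summable for $d\ge5$. Since
$$(n+1)^{6/5}\le\sum_{k=0}^n\big[(k+1)^{1/5}+(n-k+1)^{1/5}\big],$$
we see that $G^{6/5}\le2G^{1/5}*G^0$ is bounded. This handles the walks in (2.4) with $\operatorname{diam}(\omega)^2\le|\omega|^{11/10}$. By Lemma 2.2, the other $n$-step walks have total weight that decays faster than any power of $n$. As $[\omega]\le2n^2$, this proves (2.4).

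Next, since $(e^{|y|}-1)^2\le2(\cosh2y-1)$, it follows from (2.2) that $\|G_z(x)(e^{m|x_1|}-1)\|_2\to0$ as $z\uparrow z_c$. By (a), for small $\delta$ we therefore have
$$\sum_{x\ne0}G_z(x)^2e^{2m|x_1|}\le\tfrac12.\tag{2.5}$$

The one-loop diagram has $\Delta=0$, and it is bounded by (2.4) after removal of its last step. For an $N$-loop diagram with $N\ge2$ and lines $\omega^l$, we use
$$[\omega]^{12/11}\le(2N)^3\sum_l[\omega^l]^{12/11}.$$
In the $l$th term we bound $e^{m|\Delta(\omega)|}$ by $\prod_{l'\ne l}e^{m|\Delta(\omega^{l'})|}$. This is valid because the other lines connect $y_1$ to $y_N$. We apply (2.4) to line $l$ and (2.5) to the others, at least $N$ of which have positive length. The result is $O\big(N^4(\tfrac12)^{N/2}(\tfrac32)^{(N-2)/2}\big)$, which is summable in $N$. ∎

By Proposition 2.1, each $q_z(r)$ is continuous up to $z_c$, the relations (2.1) extend to $z_c$, and $\sigma_z^2\to\sigma^2:=\sigma^2_{z_c}>0$. We record that
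$$\sum_{\omega\in\mathcal W}|\omega|J(\omega)z_c^{|\omega|}=\frac1A,\qquad D=A\sigma^2,\qquad m^2\sim\frac{2t}D.\tag{2.6}$$
The first relation follows from $1-\hat J^{(0)}_z(0)\sim t/A$. The second follows from the identity $\sum_xx_1^2G_z(x)=\sigma_z^2\chi(z)^2$, whose left-hand side is asymptotic to $AD/t^2$. The third then follows from (2.3).

## 3 Proof of the Factorisation Theorem

*Proof of Theorem 1.3.* We write $F_\theta(i,j)=(\delta_0-q_z)(i-j)+E_\theta(i,j)$, where
$$E_\theta(i,j)=\sum_{\omega\in\mathcal W(i,j)}J(\omega)\big(z^{|\omega|}-w_\theta(\omega)\big).$$

*The bulk term.* For $l\ge1$ and $r\in\mathbb Z$, let $\varphi_l(r)=\sinh(m(l-|r|)_+)/\sinh m$, interpreted as $(l-|r|)_+$ when $m=0$. Direct computation gives
$$2\cosh(m)\,\varphi_l(r)-\varphi_l(r+1)-\varphi_l(r-1)=2\cosh(ml)\,\delta_0(r)-\delta_l(r)-\delta_{-l}(r).$$
We define $\rho_z(r)=e^{m(r+1)}\sum_{l\ge1}q_z(l)\varphi_l(r)$. The tilted kernel has mass one, that is, $\sum_lq_z(l)\cosh ml=1$. Summation of the above identity against $q_z(l)$ therefore yields
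$$e^{mr}(\delta_0-q_z)(r)=[\rho_z(r)-\rho_z(r-1)]-e^{-2m}[\rho_z(r+1)-\rho_z(r)].\tag{3.1}$$
Since $\sinh(mk)/\sinh m\le ke^{m(k-1)}$ for integers $k\ge0$, we have
$$\sum_re^{m(r+1)}\varphi_l(r)\le l^2e^{ml}.\tag{3.2}$$
By the third moment bound in (2.1), the series defining $\rho_z$ converges in $\ell^1(\mathbb Z)$ uniformly in $z\in[z_c-\delta,z_c]$. Hence $z\mapsto\rho_z$ is continuous in $\ell^1(\mathbb Z)$.

*The wall term.* For $r,s\in\mathbb N$, we define
$$R_\theta(r,s)=\rho_z(r-s)+\mathcal E_\theta(r,s),\qquad \mathcal E_\theta(r,s)=\sum_{i\ge r,\ j\ge s}e^{-2m(i-r)}e^{m(i-j)}E_\theta(i,j).\tag{3.3}$$
A walk $\omega\in\mathcal W(i,j)$ contributes to $\mathcal E_\theta$ an operator of rank at most one. This operator is continuous in $\theta$, and its norm on $\ell^1$ is at most
$$(i+1)e^{m|i-j|}\,|J(\omega)|\,\big|z^{|\omega|}-w_\theta(\omega)\big|.\tag{3.4}$$
It vanishes unless $i\le|\omega|$, so only finitely many walks of each length contribute. By Fatou's lemma, (1.7) extends to $\overline\Theta$. The walks longer than $n$ thus contribute $O(n^{-1/11})$ in norm, uniformly on $\overline\Theta$. It follows that $\mathcal E_\theta$ is compact and norm-continuous.

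*Proof of (i).* Let $\psi=\Sigma\xi$, extended by zero to the negative integers, so that $\psi(i)-\psi(i-1)=\xi(i)$. Convolution of (3.1) with $\psi$ gives
$$\sum_je^{m(i-j)}(\delta_0-q_z)(i-j)\psi(j)=(\rho_z*\xi)(i)-e^{-2m}(\rho_z*\xi)(i+1).$$
By (3.3), we likewise have
$$\sum_je^{m(i-j)}E_\theta(i,j)\psi(j)=\mathcal E_\theta\xi(i)-e^{-2m}\mathcal E_\theta\xi(i+1).$$
The sum of these two identities is
$$e^{mi}(F_\theta u)(i)=R_\theta\xi(i)-e^{-2m}R_\theta\xi(i+1)=c\delta_0(i)\qquad(i\ge0).$$
By Proposition 2.1 and (1.7), the series defining $Q_\theta$ has bounded absolute row sums. For $\theta\in\Theta$ we may therefore apply $S_\theta F_\theta=I$ to the bounded function $u$.

*Proof of (ii).* It remains to invert the Toeplitz operator $T(\rho)=(\rho(r-s))_{r,s\ge0}$ for $\rho=\rho_{z_c}$. This is Krein's argument [Kre58]. By (3.1) and (2.1), the symbol $\hat\rho(k)=(1-\hat q_{z_c}(k))/(2-2\cos k)$ is bounded below by a positive constant. By the Wiener–Lévy theorem, $\log\hat\rho$ has summable Fourier coefficients.

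We split these coefficients according to the sign of the index and exponentiate. This gives $\rho=\rho_-*\rho_+$, where $\rho_\pm$ and their convolution inverses are summable and supported on $\pm\mathbb N$. Then $T(\rho)=T(\rho_-)T(\rho_+)$, and each factor is invertible. ∎

## 4 The inert wall

In this section $d\ge5$ and $a=1$, and we write $S_z,Q_z,F_z,R_z$. The set $\Theta=[z_c-\delta,z_c)\times\{1\}$ satisfies Assumption 1. Indeed, the row sums of $S_z$ are at most $\chi(z)$. Also, a walk contributes to (1.7) only if it leaves $\mathbb H$, which requires $i+1\le\operatorname{diam}(\omega)$. The sum of $i+1$ over its vertical translates is then at most $\operatorname{diam}(\omega)^2$, and Proposition 2.1 applies.

### 4.1 Absence of resonance: proof of Theorem 1.1(i)

We write $\langle\cdot,\cdot\rangle$ for the standard pairing on $\mathbb N$. With $i(\omega)=-\min_k\omega_1(k)$, translation of walks gives
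$$\sum_{i,j}Q_z(i,j)\,\Phi(i,j)=\sum_{\omega\in\mathcal W}J(\omega)z^{|\omega|}\sum_{i\ge i(\omega)}\Phi(i,i+\Delta(\omega)).\tag{4.1}$$

**Lemma 4.1.** *Let $\psi:\mathbb N\to\mathbb R$ have a finite limit $\psi_\infty$. Let $\lambda,\lambda'\ge0$ with $\lambda+\lambda'>0$. Suppose that $e^{\lambda mi}u(i)$ and $e^{\lambda'mi}u'(i)$ converge uniformly to $\psi(i)$ as $z\uparrow z_c$. Then*
$$\langle u',(Q_{z_c}-Q_z)u\rangle=\frac{\sigma^2m}{2(\lambda+\lambda')}\big[\psi_\infty^2+o(1)\big].$$

*Proof.* We apply (4.1) with $\Phi(i,j)=u'(i)u(j)$. The inner sum is $O(1/m)$ uniformly in $\omega$. For fixed $\omega$, it is $(\psi_\infty^2+o(1))/((\lambda+\lambda')m)$. Also, $(z_c^{|\omega|}-z^{|\omega|})/t$ increases to $|\omega|z_c^{|\omega|}$. The claim follows from dominated convergence and (2.6), since $t/A\sim\frac12\sigma^2m^2$. ∎

The next proposition needs no small parameter. The point is that a null vector would make the wall act as a mirror, which is impossible because the wall only removes walks.

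**Proposition 4.2.** *The operator $R_{z_c}$ is invertible on $\ell^1(\mathbb N)$.*

*Proof.* By Theorem 1.3(ii), it suffices to prove injectivity. Suppose $R_{z_c}\xi=0$ with $\xi$ real. Then $\psi=\Sigma\xi$ has a limit $\psi_\infty$, and $F_{z_c}\psi=0$. Let $z\uparrow z_c$, and set $\eta(i)=e^{-mi/2}$ and $u=\eta\psi$. Since $\psi=Q_{z_c}\psi$,
$$\langle u,F_{z_c}u\rangle=\frac12\sum_{i,j}Q_{z_c}(i,j)\psi(i)\psi(j)(\eta(i)-\eta(j))^2=\frac{\sigma^2m}8\big[\psi_\infty^2+o(1)\big].$$
For the last equality we used (4.1). Its inner sum is $O(m\Delta^2)$ uniformly in $\omega$, and is $\frac14m\Delta^2(\psi_\infty^2+o(1))$ for fixed $\omega$. With Lemma 4.1, we obtain
$$\langle u,F_zu\rangle=\tfrac58\sigma^2m\big[\psi_\infty^2+o(1)\big].\tag{4.2}$$

For $z\in[0,z_c)$, the $F_z$ form a norm-continuous family of invertible symmetric operators on $\ell^2(\mathbb N)$, with $F_0=I$. They are therefore positive. By the Cauchy–Schwarz inequality,
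$$\langle f,u\rangle^2\le\langle f,S_zf\rangle\,\langle u,F_zu\rangle\qquad(f\in\ell^2).\tag{4.3}$$

Now $S_z(i,j)\le\Gamma_z(i-j)$, where $\Gamma_z(r)=\sum_{x:x_1=r}G_z(x)$ has Fourier transform $1/(1-\hat q_z)$. By (2.1) and (2.3), we have $1-\hat q_z(k)\gtrsim m^2+k^2$ and $m^{-2}(1-\hat q_z(mk))\to\frac12\sigma^2(1+k^2)$. Hence
$$\sup_r\Gamma_z(r)\lesssim 1/m,\tag{4.4}$$
and, by Parseval's identity and dominated convergence,
$$\langle\eta,S_z\eta\rangle\le\frac{2+o(1)}{\sigma^2m^3}\int_{\mathbb R}\frac{dk}{2\pi}\frac1{(k^2+\frac14)(k^2+1)}=\frac{4+o(1)}{3\sigma^2m^3}.$$

Since $m\langle\eta,u\rangle\to\psi_\infty$, the choice $f=\eta$ in (4.3) gives $\psi_\infty^2\le\frac56\psi_\infty^2$. Thus $\psi_\infty=0$, and (4.2) is $o(m)$. The choice $f=\delta_i$, with (4.4), now gives $\psi(i)=0$ for each $i$. ∎

*Proof of Theorem 1.1(i).* By norm continuity, $R_z$ is invertible for $z$ near $z_c$, and $R_z^{-1}\delta_0\to R_{z_c}^{-1}\delta_0$ in $\ell^1$. By Theorem 1.3(i), $e^{mi}H_z(i)=\Sigma R_z^{-1}\delta_0(i)$. This converges uniformly to $\Sigma R_{z_c}^{-1}\delta_0(i)$, which equals $H_{z_c}(i)$ by monotone convergence. In particular, $\kappa$ exists and is finite, and $F_{z_c}H_{z_c}=\delta_0$.

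By cutting a walk at a lowest vertex, we find that
$$\chi(z)\le\Big(\sum_iH_z(i)\Big)^2=\frac{\kappa^2+o(1)}{m^2}.$$
As $\chi(z)\asymp m^{-2}$, this shows that $\kappa>0$. Finally, by symmetry of the matrices,
$$H_{z_c}(0)-H_z(0)=\langle H_{z_c},F_zH_z\rangle-\langle F_{z_c}H_{z_c},H_z\rangle=\langle H_{z_c},(Q_{z_c}-Q_z)H_z\rangle.$$
By Lemma 4.1 this is asymptotic to $\frac12\sigma^2\kappa^2m$, and $\sigma^2=D/A$. ∎

### 4.2 Half-space walks: proof of Theorem 1.1(ii)

Part (i) gives information that is averaged over the length. We remove the average by applying (1.6) at an interior step.

Let $f_s(y)=y(2\pi s^3)^{-1/2}e^{-y^2/2s}$ be the density of the time at which Brownian motion from $y>0$ hits $0$. Its Laplace transform in $s$ is $e^{-y\sqrt{2\lambda}}$. We use the following description of the meander [DIM77]. Start Brownian motion at time $s\in(0,1)$ from the measure $f_s(y)\,dy$, and keep only the paths that stay positive until time $1$. The resulting measure is $(2\pi)^{-1/2}$ times the law of the meander on $[s,1]$.

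*Step 1: averaged convergence.* Let $\pi_n$ be the measure with mass $n^{-1/2}h_k(i)z_c^k$ at $(k/n,\,i/\sqrt{Dn})$, for $k,i\in\mathbb N$. By (1.3) and (2.6), for $\lambda>0$ and $\lambda'\ge0$,
$$\int e^{-\lambda s-\lambda'y}\,d\pi_n\to\frac{\kappa\sqrt D}{\sqrt{2\lambda}+\lambda'}.$$
By the continuity theorem for Laplace transforms, $\pi_n$ converges weakly on each strip $[0,\eta]\times[0,\infty)$ to $\kappa\sqrt D\,f_s(y)\,ds\,dy$.

*Step 2: fixed length.* Fix $\eta\in(0,1)$ and let $T=\lfloor\eta n\rfloor$. Let $\Phi$ be a bounded continuous function of
$$\big(X_1(s),\ X_\perp(s)-X_\perp(\eta)\big)_{s\in[\eta,1]},$$
where $X_\perp$ denotes the last $d-1$ coordinates. Summation of (1.6) over $p=1,\dots,T$ gives
$$Tz_c^n\sum_{\omega\in\mathcal H_n}\Phi=\sum_{\gamma\in\mathcal W}J(\gamma)z_c^{|\gamma|}\sum_{k<T}\min\{|\gamma|,T-k\}\sum_{\omega'\in\mathcal H_k}z_c^k\,\Psi_n(\omega',\gamma),\tag{4.5}$$
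where, with $\circ$ denoting concatenation,
$$\Psi_n(\omega',\gamma)=\sum_{\omega''\in\mathcal S_{n-k-|\gamma|}}z_c^{|\omega''|}\,\Phi(\omega'\circ\gamma\circ\omega'')\,\mathbf 1\{\omega'\circ\gamma\circ\omega''\subset\mathbb H\}.$$
The functions $\Psi_n$ are uniformly bounded, and $\sum_{k\le n}h_kz_c^k\lesssim\sqrt n$ by Step 1. After division by $\sqrt n$, the $\gamma$ term of (4.5) is therefore $O(|\gamma||J(\gamma)|z_c^{|\gamma|})$. This is summable, so we may take the limit with $\gamma$ fixed.

The finitely many $k$ with $k+|\gamma|>T$ are negligible. For the other $k$, the function $\Psi_n$ depends on $\omega'$ only through $k$ and the final height $i$. If $k/n\to s\in(0,\eta)$ and $i/\sqrt{Dn}\to y>0$, then input (a) gives
$$\Psi_n\to A\,\mathbb E_{s,y}\big[\Phi;\ X_1>0\text{ on }[s,1]\big].$$
Here the expectation is for Brownian motion started at time $s$ at height $y$, under which the boundary of the event has probability zero.

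By Step 1, the extended continuous mapping theorem, and the first relation in (2.6), the right-hand side of (4.5) divided by $\sqrt n$ converges to
$$\frac1A\cdot A\cdot\kappa\sqrt D\int_0^\eta ds\,(2\pi)^{-1/2}\,\mathbb E\Phi=\eta A_1\mathbb E\Phi.$$
Here $\mathbb E$ refers to the limiting process in the theorem. Thus $\sqrt n\,z_c^n\sum_{\mathcal H_n}\Phi\to A_1\mathbb E\Phi$. The choice $\Phi=1$ gives the asymptotic formula for $h_n$.

*Step 3: short times.* We cut the walk at the times $2^j$ and $\min\{2^{j+1},n\}$. By the formula for $h_n$ and Lemma 2.2, the mean over $\mathcal H_n$ of the squared diameter of the middle piece is $O(n^{1/2}\,2^{-j/2}\,2^j)$. We sum the square roots over $2^j\le\eta n+1$, and find that $\sup_{s\le\eta}|X(s)|$ has $L^2$ norm $O(\eta^{1/4})$ for $n\ge1/\eta$. Since $\eta$ is arbitrary, this and Step 2 give convergence on $[0,1]$. ∎

### 4.3 Bridges: proof of Theorem 1.1(iii)

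We sum (1.6) over $p=1,\dots,n$ and over all $n$-step walks from $0$ whose first and last heights are minimal and maximal, respectively. The first piece is a half-space walk. So is the last piece, after reversal and reflection. Therefore
$$nb_nz_c^n=\sum_{\gamma\in\mathcal W}|\gamma|J(\gamma)z_c^{|\gamma|}\sum_{k+l=n-|\gamma|}h_kh_lz_c^{k+l}\,P_{k,l}(\gamma).$$
Here $P_{k,l}(\gamma)$ is the probability that the concatenation satisfies the height constraint, when the outer pieces are independent and uniform in $\mathcal H_k$ and $\mathcal H_l$. By part (ii), the inner sum is uniformly bounded.

Let $(Y,M)$ and $(Y',M')$ be the endpoint and maximum of two independent meanders. For fixed $\gamma$ and $k/n\to s\in(0,1)$, part (ii) shows that $P_{k,l}(\gamma)$ converges to
$$P(s)=\mathbb P\Big(\max\{\sqrt s\,M,\sqrt{1-s}\,M'\}\le\sqrt s\,Y+\sqrt{1-s}\,Y'\Big).$$
Equality in this event has probability zero, since $Y$ and $Y'$ have densities. By dominated convergence and (2.6),
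$$nb_nz_c^n\to\frac{A_1^2}{A}\,\mathcal I,\qquad \mathcal I=\int_0^1\frac{P(s)\,ds}{\sqrt{s(1-s)}}.$$

To compute $\mathcal I$, let $f^L_s(y)$ be the part of $f_s(y)$ due to paths that stay below $L$. By time reversal, $f_s^L(y)\,dy=(2\pi s)^{-1/2}\,\mathbb P(\sqrt sY\in dy,\ \sqrt sM\le L)$. By scaling, for every $u>0$,
$$\frac{\mathcal I}{2\pi}=\int_0^uds\int_0^\infty dL\int_0^Ldy\;f^L_s(y)f^L_{u-s}(L-y).$$
We integrate against $e^{-u/2}du$ and use $\int_0^\infty e^{-s/2}f_s^L(y)\,ds=\sinh(L-y)/\sinh L$. This gives
$$\frac{\mathcal I}\pi=\int_0^\infty\frac{L\cosh L-\sinh L}{2\sinh^2L}\,dL=\frac12\Big[-\frac L{\sinh L}\Big]_0^\infty=\frac12 .$$
Thus $\mathcal I=\pi/2$. ∎

## 5 The adsorbing wall

In this section $d$ is large and $d'=d-1$. The letter $C$, and the constants in terms $O(d^{-p})$, do not depend on $d$. Other implicit constants may depend on $d$.

Let $z(a)=e^{-\mathcal F(a)}$, which is continuous in $a$. Directed walks in the wall give $Z_n(a)\ge(d'a)^n$. Hence
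$$a\,z(a)\le1/d',\tag{5.1}$$
and in particular $a_c<3$.

Let $\bar Z_n$ be the supremum, over starting points in $\mathbb H$, of the $n$-step partition function. Cutting at the first visit to the wall gives $\bar Z_n\le c_n+\sum_kc_kZ_{n-k}$, so
$$\sum_n\bar Z_nz^n\le\chi(z)\Big(1+\sum_nZ_nz^n\Big)<\infty\qquad(z<z(a)).\tag{5.2}$$
Also, $\bar Z_n$ is submultiplicative and at least $Z_n$, so $\bar Z_n\ge z(a)^{-n}$. We take
$$\Theta=\{(z,a):1\le a\le3,\ z_c-\delta\le z<z(a)\},\qquad\theta_c=(z_c,a_c)\in\overline\Theta.$$

A step is *vertical* if it changes the height. The next proposition is proved in Section 5.3.

**Proposition 5.1.** *For $d$ sufficiently large there is a $\delta>0$ such that, for all $\theta\in\Theta$ and $x\in\mathbb H$,*
$$\sum_{\omega:\ \omega(0)=x,\ |\omega|\ge2}|\omega|^4e^{m|\Delta(\omega)|}\,|J(\omega)|\,w_\theta(\omega)\le Cd^{-1}.\tag{5.3}$$
*The walks with a vertical step contribute at most $Cd^{-3/2}$.*

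By Fatou's lemma, these bounds extend to $\overline\Theta$. By letting $x_1\to\infty$, they also hold with $z^{|\omega|}$ in place of $w_\theta$. A walk from height $i$ that reaches the wall has $|\omega|^2\le4|\omega|^4/(i+1)^2$. Consequently,
$$\sum_{i,j\ge0}\ \sum_{\substack{\omega\in\mathcal W(i,j):\ |\omega|\ge2\\ \min\omega_1\le0}}|\omega|^2e^{m|i-j|}\,|J(\omega)|\,\big(z^{|\omega|}+w_\theta(\omega)\big)\le Cd^{-1},\tag{5.4}$$
again with $Cd^{-3/2}$ for walks with a vertical step.

The walks in (5.4) have $i+1\le2|\omega|$. The only one-step walks that contribute to (1.7) are the $2d'$ steps in the wall. Thus (5.2) and (5.4) verify Assumption 1. We decrease $\delta$ so that $z\ge1/(2d)$ and $m\le d^{-1/2}$ on $\overline\Theta$.

### 5.1 Free energy: proof of Theorem 1.2(i)

*Step 1: an exact formula.* For $l\ge1$, all walks that contribute to $q_z(l)$ have a vertical step. By (3.2) and Proposition 5.1, $\|\rho_z-ze^m\delta_0\|_1\le Cd^{-3/2}$. Similarly, a walk that contributes to $E_\theta(i,j)$ with $(i,j)\ne(0,0)$ has a vertical step and length at least two. By (3.4) and (5.4), we can therefore write
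$$R_\theta\xi=z(I+\mathcal N_\theta)\xi+E_\theta(0,0)\,\xi(0)\,\delta_0,\qquad\|\mathcal N_\theta\|\le Cd^{-1/2},$$
with $\mathcal N_\theta$ and $E_\theta(0,0)$ continuous on $\overline\Theta$.

Let $\xi=(I+\mathcal N_\theta)^{-1}\delta_0$, and define
$$\psi_\theta=\frac{\Sigma\xi}{\xi(0)},\qquad W(\theta)=\frac z{\xi(0)}+E_\theta(0,0).\tag{5.5}$$
Both are continuous on $\overline\Theta$, the former in the supremum norm. Also $\psi_\theta(0)=1$ and $\|\psi_\theta-1\|_\infty\le Cd^{-1/2}$. Since $R_\theta\xi=\xi(0)W(\theta)\delta_0$, Theorem 1.3(i) shows that $u_\theta(i)=e^{-mi}\psi_\theta(i)$ obeys $F_\theta u_\theta=W(\theta)\delta_0$. For $\theta\in\Theta$, it also gives $W(\theta)=1/S_\theta(0,0)>0$ and
$$S_\theta(0,i)=\frac{e^{-mi}\psi_\theta(i)}{W(\theta)}.\tag{5.6}$$

*Step 2: zeros of $W$.* Let $a$ be slightly larger than $a_c$, so that $z_c-\delta<z(a)<z_c$. Since $\bar Z_n\ge z(a)^{-n}$ and $\chi(z(a))<\infty$, it follows from (5.2) that $\sum_iS_\theta(0,i)=\sum_nZ_nz^n$ diverges as $z\uparrow z(a)$. As $m_{z(a)}>0$, (5.6) forces
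$$W(z(a),a)=0.\tag{5.7}$$
By continuity, $W(\theta_c)=0$. Hence $\psi=\psi_{\theta_c}$ obeys $F_{\theta_c}\psi=0$. It has a limit $\psi_\infty=1+O(d^{-1/2})$.

To locate $a_c$, we note that the one-step walks contribute $-2d'z(a-1)$ to $E_\theta(0,0)$. Longer walks within the wall contribute $(a-1)O(d^{-1})$, since $a^n-1\le(a-1)na^n$. All other walks contribute $O(d^{-3/2})$. The equation $W(\theta_c)=0$ thus reads
$$z_c\big(1+O(d^{-1/2})\big)=\big(2d'z_c+O(d^{-1})\big)(a_c-1).$$
This gives $a_c=1+\frac1{2d}+O(d^{-3/2})$.

*Step 3: expansion of $W$.* Let $V(i,j)=\sum_{\mathcal W(i,j)}v(\omega)J(\omega)w_{\theta_c}(\omega)$. Since $w_\theta=w_{\theta_c}e^{gv-t|\omega|}$, Taylor's theorem gives
$$\big|w_\theta-w_{\theta_c}(1+gv-t|\omega|)\big|\le(t+|g|)^2|\omega|^2(w_\theta+w_{\theta_c}).$$
Also, $0\le w_{z_c,1}-w_{z,1}\le t|\omega|w_{\theta_c}$. Only walks with $v\ge1$ contribute to $Q_\theta-Q_{z,1}$. By (5.4), we conclude that
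$$Q_{\theta_c}-Q_\theta=(Q_{z_c,1}-Q_{z,1})-gV+O(t+g^2),\tag{5.8}$$
where the error is measured by the sum of the absolute values of all entries. The entries of $V$ are also absolutely summable.

Let $\theta\to\theta_c$ within $\Theta$. Since $u_\theta\in\ell^1$ and $F_{\theta_c}\psi=0$,
$$W(\theta)=\langle\psi,F_\theta u_\theta\rangle=\langle\psi,(Q_{\theta_c}-Q_\theta)u_\theta\rangle.$$
By (5.8) and Lemma 4.1, this equals $\alpha m-\beta g+o(m+|g|)$, where
$$\alpha=\tfrac12\sigma^2\psi_\infty^2>0,\qquad\beta=\langle\psi,V\psi\rangle=2d'z_ca_c+O(d^{-1})>0.$$
We set $\Lambda=\sqrt{D/2}\;\beta/\alpha$. By (2.6),
$$W(\theta)=\alpha\sqrt{2/D}\,\Big[\sqrt t-\Lambda g+o\big(\sqrt t+|g|\big)\Big].\tag{5.9}$$
This extends to $\overline\Theta$ by continuity. At the zero (5.7), we have $t=\mathcal F(a)-\log\mu$, and (5.9) gives $\sqrt t\sim\Lambda g$. This proves (1.4). ∎

### 5.2 Critical window: proof of Theorem 1.2(ii)

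Fix $s\in\mathbb R$ and $\lambda>\Lambda^2s^2$. Let $g=s/\sqrt N$ and $t=\lambda/N$. By part (i), $\theta\in\Theta$ for large $N$. We drop the subscript $\theta$. Let $S^{[n]}$ be the part of $S$ due to walks of length $n$, and $Q^{[>l]}$ the part of $Q$ due to walks longer than $l$. Let
$$y_n=Z_n(a)z^n=\sum_jS^{[n]}(0,j).$$

*Step 1: averaged convergence.* Let $A_2=A/\psi_\infty$. By (5.6), (5.9) and (2.6), for each $\lambda'\ge0$,
$$\frac1N\sum_ny_ne^{-\lambda'n/N}\to\frac{A_2}{\sqrt{\lambda+\lambda'}\,\big(\sqrt{\lambda+\lambda'}-\Lambda s\big)}.$$
The measures $N^{-1}\sum_ny_n\delta_{n/N}$ therefore converge weakly to the measure with continuous density
$$A_2\,e^{-\lambda u}e^{\Lambda^2s^2u}\operatorname{erfc}(-\Lambda s\sqrt u).$$
Since $y_N=e^{-\lambda}\mu^{-N}Z_N(a)$, it remains to prove that
$$\lim_{\varepsilon\downarrow0}\ \limsup_{N\to\infty}\ \max_{|n-N|\le\varepsilon N}|y_n-y_N|=0.\tag{5.10}$$

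*Step 2: a uniform bound.* We sum the coefficients of $S=I+SQ$ up to length $n$ and apply the result to $\psi$. This gives
$$\sum_{l=0}^nS^{[n-l]}Q^{[>l]}\psi=\psi-\sum_{k=0}^nS^{[k]}F\psi.\tag{5.11}$$
Since $F\psi=(Q_{\theta_c}-Q)\psi$, it follows from (5.8) that
$$|F\psi(j)|\le O(1/N)+\zeta(j)/\sqrt N,\qquad\zeta=|sV\psi|\in\ell^1.\tag{5.12}$$
Cutting at the first visit to the wall gives $S(i,j)\le\Gamma_z(i-j)+H_z(i)S(0,j)$. By Theorem 1.1(i), (4.4), (5.6) and (5.9),
$$\sup_{i,j}S(i,j)\lesssim\sqrt N,\qquad\sup_i\sum_jS(i,j)\lesssim N.\tag{5.13}$$
The right-hand side of (5.11) is thus bounded, uniformly in $n$ and $N$.

On the left-hand side, $Q^{[>0]}\psi=\psi-F\psi\ge\frac12$ for large $N$. By (5.3),
$$\|Q^{[>l]}\psi\|_\infty\le Cd^{-1}l^{-4}\qquad(l\ge1).\tag{5.14}$$
Therefore $M_n=\sup_i\sum_jS^{[n]}(i,j)$ obeys $\frac12M_n\le O(1)+\frac14\max_{k<n}M_k$. By induction, $M_n\le M$ for some $M\ge1$ that is independent of $n$ and of large $N$.

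*Step 3: the endpoint leaves the wall.* We claim that $S^{[n]}(0,j)\to0$ as $n,N\to\infty$, for each $j$. Let $\varepsilon_k(j)=\sup_iS^{[k]}(i,j)$. Since $S^{[n]}\le S^{[n-k]}S^{[k]}$ entrywise, we have $\varepsilon_n(j)\le M\varepsilon_k(j)$ for $n\ge k$.

Let $\eta_l=z_c^l\max_r\#\{\omega\in\mathcal S_l:\Delta(\omega)=r\}$. This tends to zero as $l\to\infty$, by input (a). An $l$-step walk that ends at height $i>l$ does not meet the wall. Hence, by symmetry,
$$S^{[k]}(i,j)\le\varepsilon_k(i)\le M\varepsilon_l(i)\le M\eta_l\qquad(i>l,\ k\ge l).$$
At $\theta_c$, there is a $k\ge l$ with $\sum_{i\le l}S^{[k]}(i,j)<\eta_l$, as otherwise the first bound of (5.13) would fail for $s=0$. By continuity, the same $k$ works at $\theta$ for large $N$. Then $\varepsilon_k(j)\le M\eta_l$, so $\varepsilon_n(j)\le M^2\eta_l$ for all $n\ge k$. This proves the claim.

*Step 4: proof of (5.10).* Let $\bar q_l=\sum_{\omega\in\mathcal W:|\omega|>l}J(\omega)z_c^{|\omega|}$. By (5.3), $Q^{[>l]}\psi(j)\to\psi_\infty\bar q_l$ as $j,N\to\infty$. Let $r_n$ be the right-hand side of (5.11) evaluated at $0$. By Steps 2–3 and (5.14),
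$$r_n=\psi_\infty\sum_{l=0}^n\bar q_l\,y_{n-l}+o(1),$$
where the error is bounded and tends to zero as $n,N\to\infty$. Since $\bar q_0=1$ and $\sum_{l\ge1}|\bar q_l|\le C/d<1$, the sequence $\bar q$ has a convolution inverse $p\in\ell^1(\mathbb N)$. Thus
$$\psi_\infty y_n=\sum_{l=0}^np_l\,r_{n-l}+o(1).$$
As $r_n$ is bounded, it suffices to prove (5.10) with $r$ in place of $y$.

By (5.12), for $n<n'$,
$$|r_{n'}-r_n|\lesssim\frac{n'-n}N+\tilde\pi_N\Big(\Big(\frac nN,\frac{n'}N\Big]\Big),\qquad\tilde\pi_N=\frac1{\sqrt N}\sum_k\big(S^{[k]}\zeta\big)(0)\,\delta_{k/N}.$$
By (5.6) and (5.9), the Laplace transform of $\tilde\pi_N$ converges to a multiple of
$$\frac1{\sqrt{\lambda+\lambda'}-\Lambda s}=\frac1{\sqrt{\lambda+\lambda'}}+\frac{\Lambda s}{\sqrt{\lambda+\lambda'}\,\big(\sqrt{\lambda+\lambda'}-\Lambda s\big)}.$$
This is the transform of an absolutely continuous measure. Hence $\tilde\pi_N$ converges weakly to a measure with no atoms, and (5.10) follows. ∎

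### 5.3 Bootstrap argument: proof of Proposition 5.1

We follow Slade's bootstrap method [Sla87]. The Fourier transform is taken only in the $d'$ directions parallel to the wall, so it is operator-valued.

Let $f(x,y)$ be a kernel on $\mathbb H$ that is invariant under translations parallel to the wall. For $k\in[-\pi,\pi]^{d'}$, let $\hat f(k)$ be the operator on $\ell^2(\mathbb N)$ with entries $\sum_{y\in\mathbb Z^{d'}}f((j,0),(j',y))e^{-ik\cdot y}$. Integrals over $k$ are normalised to have total mass one. By Parseval's identity,
$$\|f\|_2^2:=\sup_x\sum_yf(x,y)^2\le\int\|\hat f(k)\|^2\,dk.\tag{5.15}$$

Let $\lambda(k)=1-\frac1{d'}\sum_j\cos k_j$. For each fixed $p$ and $d'>2p$,
$$\int\lambda^{-p}\,dk\le C_p,\qquad\int(1-\lambda)^4\,dk\le Cd^{-2}.\tag{5.16}$$
For the first bound, write $\lambda$ as an average of its analogues over sets of $2p+1$ coordinates, and apply Jensen's inequality. The second is a fourth moment of an average of bounded, independent, centred variables.

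Fix $a\in[1,3]$ and $z<z(a)$. Let $\mathcal G(x,y)=\sum_{\omega:x\to y}K(\omega)w_\theta(\omega)$. Let $P$ be its one-step part and $P^\perp$ the vertical part of $P$. Let $\Pi(x,y)=\sum_{\omega:x\to y,\,|\omega|\ge2}J(\omega)w_\theta(\omega)$. By (5.1),
$$\|\hat P^\perp(k)\|\le2/d',\qquad\|\hat P(k)\|\le2|1-\lambda(k)|+2/d'.$$
The bootstrap function is $\mathsf b(z)=\sup_k\lambda(k)\|\hat{\mathcal G}(k)\|$. It is continuous on $[0,z(a))$ by (5.2), and $\mathsf b(0)=2$.

*Step 1: diagrammatic bounds when $\mathsf b(z)\le9$.* Let
$$L(x,y)=\sum_{\omega:x\to y}(1+|\omega|)^4K(\omega)w_\theta(\omega),\qquad L'=L-I.$$
An $n$-step walk can be cut into five pieces in $\binom{n+4}4$ ways, so $L\le24\,\mathcal G^5$ entrywise, where the power is a matrix power. Removal of the first step gives $L'\le16PL$. By (5.15), (5.16) and the Cauchy–Schwarz inequality,
$$\|L\|_2\le C,\qquad\|P\|_2\le\|L'\|_2\le Cd^{-1/2}.\tag{5.17}$$

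In an $N$-loop diagram with $N\ge2$, we use $|\omega|^4\le\prod_l(1+|\omega^l|)^4$. We bound one line between $y_{N-1}$ and $y_N$ by its supremum, which is at most its norm (5.15). We then sum over $y_N,y_{N-1},\dots,y_2$, in that order. Each vertex has exactly two remaining lines when its turn comes, so the Cauchy–Schwarz inequality applies without translation invariance. The diagram is at most $\|L'\|_2^{N+1}\|L\|_2^{N-2}$, and the sum over $N\ge2$ is $O(d^{-3/2})$.

The one-loop diagram is at most $(PL')(x,x)\le Cd^{-1}$. A closed walk with a vertical step has at least two such steps, so these walks contribute at most $16(LP^\perp LP^\perp L)(x,x)\le Cd^{-2}$. This proves both bounds of Proposition 5.1 without the factor $e^{m|\Delta|}$, provided that $\mathsf b(z)\le9$.

*Step 2: $\mathsf b(z)\le9$ implies $\mathsf b(z)\le8$.* If $2dza\le\frac12$, then $\|\hat{\mathcal G}(k)\|\le2$ and $\mathsf b(z)\le4$. Otherwise $2d'z\ge\frac17$.

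By Step 1, the expansion converges absolutely on $[0,z]$, and (1.6) gives $\hat{\mathcal G}(k)^{-1}=I-\hat P(k)-\hat\Pi(k)$ there. All of these operators are real and symmetric. The operator $\hat{\mathcal G}(0)$ is positive, since it is norm-continuous and invertible on $[0,z]$ and equals $I$ at $0$.

Since $a\ge1$, we have $\hat P(0)-\hat P(k)\ge2d'z\,\lambda(k)$ as operators. By the Schur test and the lattice symmetries parallel to the wall,
$$\|\hat\Pi(0)-\hat\Pi(k)\|\le\frac{|k|^2}{2d'}\sup_x\sum_y|y-x|^2|\Pi(x,y)|\le Cd^{-1}\lambda(k).$$
Therefore $\hat{\mathcal G}(k)^{-1}\ge(\frac17-Cd^{-1})\lambda(k)\ge\frac18\lambda(k)$, as required. By continuity, $\mathsf b\le8$ on all of $[0,z(a))$.

*Step 3: the tilt.* Let $\theta\in\Theta$. The one-loop diagram has $\Delta=0$. In the other diagrams, we place a factor $e^{m|\Delta|}$ on every line. Since $e^{m|\Delta|}\le1+m|\omega|e^{m|\Delta|}$, this increases $L$ and $L'$ by at most $m\,\mathcal U_m$, where
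$$\mathcal U_s(x,y)=e^{s|x_1-y_1|}\sum_{\omega:x\to y}(1+|\omega|)^5K(\omega)w_\theta(\omega).$$
It suffices to bound $\|\mathcal U_m\|_2$ uniformly on $\Theta$, by a constant that may depend on $d$. Indeed, for small $\delta$ we then have $m\|\mathcal U_m\|_2\le d^{-1/2}$. The tilted lines thus obey (5.17), and Step 1 applies to them.

Let $s<m$ and $y_1\ge x_1$. We cut the walk at its last visit to height $x_1$. The second piece has no step in the wall, so it has its bulk weight, and it carries the entire tilt. Let $Y(x,y)=e^{s(y_1-x_1)}G_z^{*6}(y-x)$ for $x,y\in\mathbb H$. Together with the symmetric case $y_1<x_1$, this gives
$$\mathcal U_s\le C\big(\mathcal G^6Y+Y^{\mathsf T}\mathcal G^6\big).$$
The operator $\hat Y(k)$ is Toeplitz with symbol of modulus $|1-\hat J_z^{(s)}(\cdot,k)|^{-6}$. The tilted infrared bound (2.1) therefore gives $\|\hat Y(k)\|\lesssim|k|^{-12}$. By Step 2 and (5.15),
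$$\|\mathcal U_s\|_2^2\lesssim\int|k|^{-48}\,dk,$$
which is finite for $d'>48$. We let $s\uparrow m$ by monotone convergence, and the proof is complete. ∎
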